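\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\Lb}{\underline{L}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Er}{\mathrm{Er}}
\newcommand{\lin}{\mathrm{lin}}

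\begin{document}
\title[Blow-up of small solutions of semilinear wave equations]{On the lifespan and blow-up of small solutions of semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\Box\phi=F(\p\phi)$ with small compactly supported data, where $F$ is an arbitrary quadratic form in two or three space dimensions, or an arbitrary cubic form in two space dimensions. The method of John and H\"ormander bounds the lifespan from below by an explicit quantity computed from the radiation field of the data. The sharpness of this bound is well understood for shock-forming quasilinear equations. For semilinear equations it has been available only for radial solutions of particular examples.

We prove that the bound is sharp for every such $F$, with no symmetry, sign or non-degeneracy assumption on the data. We also show that the boundary of the maximal development contains a spacelike hypersurface on which $\p\phi$ blows up at the ODE rate. It follows that the null condition, or the Agemi condition in the cubic case, is necessary as well as sufficient for small data global existence. In three dimensions, if the null condition fails, zero is the only global solution whose data are supported in the unit ball and small in a fixed Sobolev norm.

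The proof uses the slightly spacelike cones that Q.~Wang introduced to prove exterior stability. We push these cones forward until they touch the singular set of the asymptotic equation. At the point of contact the singular set is automatically spacelike, and a large Lorentz boost turns the solution into a small perturbation of a stable ODE blow-up.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem in $\R^{1+n}$
\begin{equation}\label{eq}
\left\{\begin{array}{l}
\Box\phi=F(\p\phi),\\
\phi|_{t=0}=f,\quad \p_t\phi|_{t=0}=g,
\end{array}\right.
\end{equation}
where $\phi$ is real-valued, $f,g\in C_c^\infty(\R^n)$, and $F$ is a real homogeneous polynomial of degree $p\ge2$ on $\R^{1+n}$.\footnote{Our conventions are $\Box=\p_t^2-\Delta$, $\p=(\p_t,\nabla)$, $r=|x|$, $\omega=x/r$, $u=t-r$, $L=\p_t+\p_r$ and $\Lb=\p_t-\p_r$.} We set
\[
q=\frac{n-1}{2},\qquad \nu=\frac1{p-1},\qquad \ell=(1,-\omega),\qquad P(\omega)=F(\ell).
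\]
Here $q$ is the decay rate of a free wave and $\nu$ is the blow-up rate of the ODE $\dot y=y^p$.

If $q>\nu$, small solutions are global \cite{K1}. For $n\ge2$ this leaves the three cases
\begin{equation}\label{cases}
(n,p)=(3,2),\quad (2,3),\quad (2,2),
\end{equation}
which we treat together. We call the first two \emph{critical}. The slow time is $\fs(t)=\log t$ in the critical cases and $\fs(t)=2\sqrt t$ if $(n,p)=(2,2)$.

\subsection{Main problem}
Let $\phi_\lin$ be the free wave with data $(f,g)$. Its radiation field and the John--H\"ormander constant are
\begin{equation}\label{defm}
\cR(u,\omega)=\lim_{r\to\infty}r^q\,\p_t\phi_\lin(u+r,r\omega),\qquad
\fm(f,g)=\sup_{u,\omega}\frac{p-1}{2}P(\omega)\cR(u,\omega)^{p-1}\ge0 .
\end{equation}
Along outgoing rays, $V=r^q\p_t\phi$ formally obeys the asymptotic equation
\begin{equation}\label{asym}
\frac{dV}{d\fs}=\frac12P(\omega)V^p,\qquad V|_{\fs=0}=\cR,
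\end{equation}
whose solution first blows up at $\fs=1/\fm$. No solution of this ODE blows up in the future precisely when
\begin{equation}\label{null}
P(\omega)z^{p-1}\le0\qquad\text{for all }\omega\in\Sph^{n-1},\ z\in\R.
\end{equation}
For $p=2$ this is the null condition $P\equiv0$. For $p=3$ it is the Agemi condition $P\le0$.

Suppose that \eqref{null} fails. We ask whether small solutions of \eqref{eq} do blow up, whether they do so at the time predicted by \eqref{asym}, and what kind of singularity they form.

\begin{theorem}[Rough form of the main result]\label{rough}
Assume \eqref{cases} and suppose that \eqref{null} fails. Let $f,g\in C_c^\infty(\R^n)$ be not both zero. Then $\fm(f,g)>0$, and the lifespan $T_\eta$ of the solution with data $(\eta f,\eta g)$ satisfies
\begin{equation}\label{limit}
\lim_{\eta\to0^+}\eta^{p-1}\,\fs(T_\eta)=\frac1{\fm(f,g)} .
\end{equation}
At asymptotically the same slow time, the boundary of the maximal development contains a $C^1$ spacelike hypersurface on which $|\p\phi|$ blows up like the distance to the power $-\nu$.
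\end{theorem}

The precise statements are Theorems \ref{thm_main}--\ref{thm_unif}. Three comments are in order.
\begin{enumerate}
\item The function $P$ may vanish and change sign, and $F$ need not be rotation invariant. For example, the theorem covers $F=\p_t\phi\,\p_1\phi$ and $F=\p_1\phi\,\p_2\phi$. We are not aware of an earlier proof of \eqref{limit} for non-radial data even for John's equation $\Box\phi=(\p_t\phi)^2$.
\item For $n=3$ the smallness threshold can be taken independent of the shape of the data. See Theorem \ref{thm_unif}.
\item We describe a small open part of the boundary of the maximal development. We do not claim that it contains the points at which $t$ is minimal, and we do not describe the solution near those points. The exact homogeneity of $F$ is used, since $\p\phi$ becomes large.
\end{enumerate}

\subsection{Review of earlier work and motivation}
For $(n,p)=(3,2)$, small solutions exist almost globally \cite{JK,K1}, and globally under the null condition \cite{Ch1,K2}. For $(n,p)=(2,3)$, global existence under the Agemi condition is due to Hoshiga \cite{Ho} and Kubo \cite{Ku}.

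John \cite{J2} and H\"ormander \cite{H1} found the lower bound for the lifespan in terms of the radiation field for quasilinear equations, and John conjectured that it is sharp. Alinhac \cite{Al2} confirmed this under a non-degeneracy condition on the data. Christodoulou's work on shock formation \cite{Ch2} led to results without that condition: see Speck \cite{Sp1} and, for irrotational Euler flows, Klainerman--Wang--Yang--Yu \cite{KWYY}. In all these works the characteristics collapse while $\p\phi$ stays small. The solution therefore remains perturbative in suitable geometric coordinates.

For \eqref{eq} the characteristics are fixed, and $\p\phi$ must become unbounded. Lower bounds of John--H\"ormander type are due to Godin \cite{Go} in two dimensions; for three dimensions see Katayama--Kubo \cite{KK}, who also allow an obstacle. The matching upper bounds known to us concern radial solutions of particular equations. John \cite{J1} proved that all nontrivial compactly supported solutions of $\Box\phi=(\p_t\phi)^2$ in $\R^{1+3}$ break down. His proof and its successors, such as \cite{Si,Ag,Z}, rest on the positivity of the nonlinearity and do not describe the singularity.

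It is expected that failure of the null condition leads to blow-up for scalar equations \cite{HKSW}. In two dimensions, the necessity of the quadratic null condition for general scalar equations is listed as open in \cite[Section 1.1]{Y2}; we settle it for the class \eqref{eq}. The problem of describing the blow-up for John's equation is raised in \cite[Section 1]{Sp2} and \cite[Section 1.1]{Y1}.

There is also a theory for solutions that start close to a given blow-up solution. For nonlinearities depending on $\phi$, spacelike blow-up surfaces go back to Caffarelli--Friedman \cite{CF}, and their stability is studied by Kichenassamy \cite{Ki} and Kadar--Li \cite{KL}. For derivative nonlinearities we mention Speck \cite{Sp2} on a class of quasilinear equations, the one-dimensional results \cite{GLM,Gou}, and the stable blow-up on a sphere of del Pino--Gough--Musso \cite{dPGM}. Our task is to show that an arbitrary small solution enters such a regime.

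The tool comes from a stability theorem. Wang \cite{W} showed that no null condition is needed outside a Schwarzschild cone of negative mass $-M_0$, which is asymptotic to $t-r+2M_0\log r=\text{const}$. These cones are slightly spacelike. As a result, their energy flux controls the transversal derivative $\Lb\phi$ with the weight $M_0/r$. In \cite{W} the cones serve to stay away from the singularities. We use them to approach one.

\subsection{Strategy of the proofs}
We explain the ideas informally for $(n,p)=(3,2)$. Put $U=r\phi$ and $s=\log r$. The solution of \eqref{asym} is singular on a surface $s=S(u,\omega)$.

The slices of constant $t$ meet this surface first at a minimum $S_0$ of $S$, which is an unfavourable point. Near a non-degenerate minimum one has $V\sim(S_0-s+a(u-u_0)^2)^{-1}$. Integration in $u$ gives $\p_sU\sim(S_0-s)^{-3/2}$, which grows faster than $V$. Hence the terms discarded in \eqref{asym} take over shortly before the predicted blow-up.

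We use instead the time function
\[
\sigma=t-r+\log r,
\]
whose level sets are asymptotically the cones of \cite{W} with $M_0=\frac12$. The proof then has three steps.
\begin{enumerate}
\item On these cones, the sum of the standard and the $r$-weighted energy controls $\p_tU$ and $rLU$ with equal weights. The full equation differs from \eqref{asym} by terms with coefficients $O(1/r)$, which are exponentially small in the size of the data. We can therefore follow the solution up to a very small distance $\la$ from the first singular cone.
\item That cone touches the singular set at a minimum of $S+u$. There $\p_uS=-1$ and $\nabla_\omega S=0$, so the singular set has the same spacelike tangent plane as the cone. Only the vanishing of the gradient is used, which is why no non-degeneracy condition appears.
\item We boost this plane to a horizontal one and magnify. The equation becomes a small perturbation of $\Box\Phi=(\p_0\Phi-\p_3\Phi)^2$, and the solution becomes close to the ODE solution $-\log(-X^0)$. We prove that this blow-up is stable under perturbations of both the data and the equation.
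\end{enumerate}

Several techniques are borrowed. Combining the standard energy with the $r$-weighted energy of Dafermos--Rodnianski \cite{DR} on spacelike cones follows \cite{W}. In step (3), we trade derivatives for better rates in the linearized equation, as is familiar from \cite{Ch2,RS}. We then iterate over scales, as in the improvement of flatness of elliptic regularity theory. The lower bound is proved by a known method, compare \cite{LR,KMS}; we include it because we need a version that is uniform in the data.

\subsection{Structure of the paper}
Section \ref{setup} contains the set-up and the main theorems. Section \ref{prel} treats the period in which the solution is essentially free, and Section \ref{decay} gives the lower bound on the lifespan. Section \ref{ode}, which can be read independently, proves the stability of ODE blow-up. Section \ref{ext} carries out the estimates on the spacelike cones and proves Theorem \ref{thm_main}. The other two theorems are deduced in Section \ref{appl}.

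\section{Set-up and main results}\label{setup}

We use the standard local theory, for which see \cite{Al1,H2}. Smooth solutions are unique in backward light cones. Hence there is a largest relatively open set $\cD\subset\{t\ge0\}$ which contains the causal past of each of its points and carries a smooth solution of \eqref{eq}. This is the maximal development. It has the form
\[
\cD=\{0\le t<\cT(x)\},
\]
and the lifespan is $T_*=\inf\cT$. Smooth data on a spacelike hypersurface launch a smooth solution. Inside the domain of dependence, this solution can be continued along a spacelike foliation for as long as its derivatives of order at most four stay bounded in $L^2$ on the leaves.

Until Section \ref{appl}, the data are supported in $\{|x|\le1\}$. Thus $\phi=0$ for $u\le-1$.

Let $\ep>0$ be a small parameter. To treat the three cases at once we put
\[
c=1\ \text{ in the critical cases},\qquad c=\exp(-\ep^{-2})\ \text{ if }(n,p)=(2,2).
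\]
We fix $N=22$ and write $\|(f,g)\|_j=\|f\|_{H^{j+1}}+\|g\|_{H^j}$.

\begin{theorem}\label{thm_main}
Assume \eqref{cases}. There are $\ep_0>0$ and $\alpha\in(0,1)$, depending only on $n$ and $F$, with the following property. Let $0<\ep\le\ep_0$, and let $f,g$ be smooth functions supported in $\{|x|\le1\}$ such that
\begin{equation}\label{data}
\|(f,g)\|_N\le c\,\ep,\qquad \fm:=\fm(f,g)\ge c\,\ep^{p-1+\frac1{10}} .
\end{equation}
\begin{enumerate}
\item The lifespan is finite, and $|\fm\,\fs(T_*)-1|\le\ep^{1/3}$.
\item There is a nonempty open set $\mathcal O\subset\R^n$ on which $\cT$ is of class $C^{1,\alpha}$, with $|\nabla\cT|<1$ and $|\fm\,\fs(\cT)-1|\le\ep^{1/3}$. For $x\in\mathcal O$,
\begin{equation}\label{profile}
\lim_{t\uparrow\cT(x)}(\cT(x)-t)^\nu\,\p\phi(t,x)=\varkappa(x)\,(1,-\nabla\cT(x)),
\end{equation}
where $\varkappa^{p-1}F(1,-\nabla\cT)=\nu(1-|\nabla\cT|^2)$. In particular $\varkappa\ne0$.
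\end{enumerate}
\end{theorem}

\begin{remark}
If $p=2$, then \eqref{profile} shows that $\phi$ itself diverges, like $-\varkappa\log(\cT-t)$. We have not tried to optimize $N$ or the exponents.
\end{remark}

\begin{theorem}\label{thm_class}
Let $n\ge2$, and let $F$ be a real homogeneous polynomial of degree $p\ge2$. Let $f,g\in C_c^\infty(\R^n)$ be not both zero, and let $T_\eta$ be the lifespan for the data $(\eta f,\eta g)$.
\begin{enumerate}
\item If \eqref{cases} holds and \eqref{null} fails, then $\fm(f,g)>0$ and \eqref{limit} holds. For small $\eta>0$ there is a nonempty open set on which $\cT$ is $C^{1,\alpha}$, $|\nabla\cT|<1$, $\fs(\cT)=(1+o(1))\fs(T_\eta)$, and \eqref{profile} holds.
\item In all other cases, $T_\eta=\infty$ for small $\eta$.
\end{enumerate}
\end{theorem}

Part (2) collects known results. We state it to show that part (1) completes the classification.

\begin{theorem}\label{thm_unif}
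Let $n=3$, and let $F$ be a quadratic form violating the null condition. There is $\ep_1>0$ such that $T_*<\infty$ for all smooth data supported in $\{|x|\le1\}$ with $0<\|(f,g)\|_{200N}\le\ep_1$. Both conclusions of Theorem \ref{thm_main} hold for these data, with $\ep=\|(f,g)\|_N$.
\end{theorem}

We now fix notation for the proof of Theorem \ref{thm_main}.\footnote{$A\les B$ and $A=O(B)$ mean $|A|\le CB$. Outside Section \ref{ode}, $C$ depends only on $n$ and $F$, and it may change from line to line, also in exponents. The parameter $\ep$ is always taken small in terms of these constants.} Put
\[
s(r)=c\,\fs(r),\qquad \rho(r)=s'(r),\qquad m=\fm/c .
\]
Then $\rho^\nu=c\,r^{-q}$ and $ms=\fm\fs$ in all three cases. When the argument of $\rho$ is omitted, it is $r$. We shall see in Lemma \ref{early} that $m\les\ep^{p-1}$. We also put
\[
s_1=\ep^{-1/2},\qquad K=\ep^{-1/4},\qquad \la=e^{-K},\qquad \rho_1=e^{-s_1/2}.
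\]
For all fixed $C,a>0$,
\begin{equation}\label{hier}
\ep^{-C}\la^a\to0\quad\text{and}\quad\la^{-C}\rho_1^a\to0\qquad\text{as }\ep\to0 .
\end{equation}
Finally,
\begin{equation}\label{rho}
r^{-1}\le\rho(r)\le e^{-s(r)},\qquad r\rho(r)\le\ep^{-2}\qquad\text{whenever } s_1/3\le s(r)\le 3/m .
\end{equation}
In the critical cases this is clear, since $\rho=r^{-1}=e^{-s}$. If $(n,p)=(2,2)$, it follows from $r\rho=s/2$, $\rho=2c^2/s$ and $s\le3\ep^{-11/10}$.

\section{Preliminary estimates}\label{prel}

Let $Z$ range over the translations, the rotations $\Omega$, the boosts and the scaling vector field. For a smooth function $w$ vanishing for $u\le-1$, define
\[
e_j[w](t)=c^{-1}\sum_{|I|\le j}\|\p Z^Iw(t)\|_{L^2},\qquad V[w]=\tfrac12\Lb(\rho^{-\nu}w).
\]
The wave zone is $\cZ=\{t\ge4,\ -1\le u\le\sqrt t\}$. Since $\rho^{-\nu}$ is a constant multiple of $r^q$,
\begin{equation}\label{polar}
\rho^{-\nu}\Box w=\big(L\Lb-r^{-2}\Delta_\omega-q(1-q)r^{-2}\big)(\rho^{-\nu}w).
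\end{equation}

\begin{lemma}\label{KS}
For all $t\ge0$ we have
\begin{equation}\label{ks1}
c^{-1}(1+t)^q\big(\langle u\rangle^{1/2}|\p w|+\langle u\rangle^{-1/2}|w|\big)\les e_2[w].
\end{equation}
In $\cZ$ we also have
\begin{equation}\label{ks2}
|\rho^{-\nu}\p w-V[w]\ell|\les t^{-3/4}e_4[w],\qquad |2LV[w]-\rho^{-\nu}\Box w|\les t^{-7/4}e_4[w].
\end{equation}
\end{lemma}

\begin{proof}
The bound for $\p w$ is the Klainerman--Sobolev inequality \cite{K1,H2}. Integrating it in $r$ from $r=t+1$ gives the bound for $w$.

In $\cZ$ we have $r\approx t$, so \eqref{ks1} gives $\rho^{-\nu}|Z^Iw|\les t^{1/4}e_4[w]$ for $|I|\le2$. The first estimate in \eqref{ks2} now follows from $|Lw|+r^{-1}|\Omega w|\les t^{-1}|Zw|$. The second follows from \eqref{polar}.
\end{proof}

For the solution $\phi$ we write
\[
e_j=e_j[\phi],\qquad y_j(t)=c^{-1}(1+t)^q\sum_{|I|\le j}\|\p Z^I\phi(t)\|_{L^\infty},\qquad e_{-1}=0 .
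\]
Commuting \eqref{eq} with $Z^I$ gives
\begin{equation}\label{comm}
|\Box Z^I\phi|\les\sum_{|I_1|+\dots+|I_p|\le|I|}|\p Z^{I_1}\phi|\cdots|\p Z^{I_p}\phi| .
\end{equation}
In each product at most one index has length greater than $N/2=11$. Hence, for $j\le N$,
\begin{equation}\label{source}
c^{-1}\sum_{|I|\le j}\|\Box Z^I\phi(t)\|_{L^2}\les\rho(1+t)\big(y_0^{p-1}e_j+y_{11}^{p-1}e_{j-1}\big),
\end{equation}
where $\rho(1+t)$ is the value of $\rho$ at $1+t$.

\begin{lemma}\label{early}
Assume \eqref{data}. Then $|\cR|\les c\,\ep\langle u\rangle^{-1/2}$. The solution exists for $s(t)\le3s_1$, and there $e_N\les\ep$. Moreover,
\begin{equation}\label{match}
\rho^{-\nu}\p_t\phi=c^{-1}\cR(u,\omega)+O(\ep^{3/2})\qquad\text{in }\cZ\cap\{s_1/3\le s(t)\le3s_1\}.
\end{equation}
\end{lemma}

\begin{proof}
We have $e_N[\phi_\lin]\les\ep$ for all $t$, so the bound on $\cR$ follows from \eqref{ks1}. Integrating the second estimate of \eqref{ks2} along a ray to infinity, and then using the first, we get
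\[
\rho^{-\nu}\p_t\phi_\lin=c^{-1}\cR+O(\ep t^{-3/4})\qquad\text{in }\cZ.
\]
By \eqref{ks1}, $y_{11}\les e_N$. The integral of $\rho(1+t)$ over $\{s(t)\le3s_1\}$ is at most $4s_1$, and $\ep^{p-1}s_1\le\ep^{1/2}$. The energy inequality, \eqref{source} and a continuity argument therefore give existence and $e_N\les\ep$ on this interval.

Since $e_N[\phi-\phi_\lin](0)\les\ep^p$, the same inequality gives $e_N[\phi-\phi_\lin]\les\ep^{3/2}$. We obtain \eqref{match} from \eqref{ks1}, because $t\ge e^{s_1/3}$ in the stated range by \eqref{rho}.
\end{proof}

\section{Decay estimates and the lower bound}\label{decay}

\begin{proposition}\label{lower}
Under the assumption \eqref{data}, $m\,s(T_*)\ge1-\ep^{1/3}$.
\end{proposition}

\begin{proof}
In this proof $s$ stands for $s(t)$ and is used as the time variable. Let $B=\ep^{1/2}$. On an interval starting at $s_1$ and contained in $\{ms\le1-\ep^{1/3}\}$, we make the bootstrap assumptions
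\begin{equation}\label{BA1}
e_N\le t^{1/100},\qquad y_0\le B .
\end{equation}
They hold at $s=s_1$ by Lemma \ref{early}. Recall from \eqref{rho} that $e^s\le t$ and $\rho(t)\ge1/t$.

Let $|I|\le N-4$ and $V_I=V[Z^I\phi]$. For $u\ge\sqrt t$, \eqref{ks1} gives
\begin{equation}\label{inside}
c^{-1}(1+t)^q|\p Z^I\phi|\les t^{-1/5}\le e^{-s_1/5}.
\end{equation}
In $\cZ$ we have $\rho(r)/\rho(t)=1+O(t^{-1/2})$. Along the outgoing rays, \eqref{ks2} gives
\begin{equation}\label{ray}
\rho^{-\nu}\p Z^I\phi=V_I\ell+O(e^{-s/2}),\qquad
2\frac{dV_I}{ds}=\big(1+O(e^{-s/2})\big)\rho^{-p\nu}\Box Z^I\phi+O(e^{-s/2}).
\end{equation}
Each ray enters $\cZ\cap\{s\ge s_1\}$ either at $s=s_1$ or at $u=\sqrt t$, and it then stays in $\cZ$. At the point of entry $|V_I|\les\ep$, by Lemma \ref{early} or \eqref{inside}.

We first improve the bound on $y_0$. Put $V=V[\phi]$ and $W=\frac{p-1}2PV^{p-1}$. By \eqref{BA1} and \eqref{ray},
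\[
\frac{dV}{ds}=\nu WV+O(e^{-s/2}),\qquad \frac{dW}{ds}=W^2+O(e^{-s/2}).
\]
For large $C$, the function $\widetilde W=\max(W,0)+Ce^{-s/2}$ therefore satisfies $d\widetilde W/ds\le\widetilde W^2$ almost everywhere. At the point of entry, \eqref{match} or \eqref{inside} gives
\[
\widetilde W\le m+C\ep^{p-\frac12}\le m':=m(1+C\ep^{2/5}),
\]
where we used \eqref{data}. Hence $W\le m'/(1-m's)$. Since $1-m's\ge\frac12\ep^{1/3}$, the equation for $V$ yields
\[
|V|\les\ep(1-m's)^{-\nu}\les\ep^{2/3}.
\]
Together with \eqref{inside} and \eqref{ray}, this shows $y_0\les\ep^{2/3}$.

For $1\le j\le11$, \eqref{comm}, \eqref{inside} and \eqref{ray} give
\[
y_j(s)\les\ep+\int_{s_1}^s\big(By_j+y_{j-1}^p\big)\,ds' .
\]
By Gronwall's inequality and induction, $y_j\les Be^{CBs}$. Then \eqref{source} gives, for $0\le j\le N$,
\[
e_j(s)\les\ep+\int_{s_1}^sB\big(e_j+e^{CBs'}e_{j-1}\big)\,ds' .
\]
A second induction yields $e_N\les\ep e^{CBs}\le\ep t^{CB}$. Both bounds in \eqref{BA1} are improved, and the proposition follows by continuity.
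\end{proof}

\section{Stability of ODE blow-up}\label{ode}

In this section $n\le3$ and $p\in\{2,3\}$. We write $e^0=(1,0,\dots,0)$, and $B_R$ is the ball of radius $R$ about the origin of $\R^n$. We fix a homogeneous polynomial $G_*$ of degree $p$ with $G_*(e^0)=\nu$. By Euler's identity its gradient has the form $G_*'(e^0)=(1+\nu,\beta)$ with $\beta\in\R^n$. We fix an integer $J\ge|\beta|$ and put $k=2J+8$. All constants depend only on $G_*$ and $J$.

We consider
\begin{equation}\label{eqG}
\Box\Phi=G(\p\Phi),
\end{equation}
where $G$ is a homogeneous polynomial of degree $p$ whose coefficients are close to those of $G_*$. The equation is invariant under translations and under the scaling $\Phi\mapsto\theta^{\nu-1}\Phi(\theta t,\theta x)$. For $a\in\R$ and small $v\in\R^n$ it has a plane solution $\Phi_{a,v}$, with gradient
\begin{equation}\label{plane}
\Pi_{a,v}=\kappa(v)\,(a+v\cdot x-t)^{-\nu}\,(1,-v),\qquad \kappa(v)=\Big(\frac{\nu(1-|v|^2)}{G(1,-v)}\Big)^\nu .
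\end{equation}

\begin{theorem}\label{thm_ode}
There are $\delta_1>0$ and $\alpha\in(0,1)$ with the following property. Suppose that smooth data for \eqref{eqG} on $\{t=-1\}\times\overline B_5$ satisfy
\[
\delta:=|G-G_*|+\|\p\Phi(-1)-e^0\|_{H^k(B_5)}\le\delta_1 .
\]
Then there is a function $\Theta$ with $\|\Theta\|_{C^{1,\alpha}(B_{1/2})}\les\delta$ such that the maximal development contains $\{-1\le t<\Theta(x),\ x\in B_{1/2}\}$. On this set,
\begin{equation}\label{expansion}
(\Theta(x)-t)^\nu\,\p\Phi(t,x)=\kappa(\nabla\Theta(x))\,(1,-\nabla\Theta(x))+O\big(\delta(\Theta(x)-t)^\alpha\big).
\end{equation}
\end{theorem}

\subsection{The linearized equation}
Write $\tau=-t$ and $\cC=\{-1\le t<0,\ |x|\le3-t\}$. For $G=G_*$, the linearization of \eqref{eqG} at $\Phi_{0,0}$ is
\begin{equation}\label{linear}
\Box\psi=\tau^{-1}\big((1+\nu)\p_t\psi+\beta\cdot\nabla\psi\big),
\end{equation}
or equivalently
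\begin{equation}\label{fuchs}
\p_t(\tau^{1+\nu}\p_t\psi)=\tau^{1+\nu}\Delta\psi+\tau^\nu\beta\cdot\nabla\psi .
\end{equation}
In this case $\kappa(v)=1+\beta\cdot v+O(|v|^2)$. The differential of \eqref{plane} at $(0,0)$ in the direction $(a,w)$ is thus
\[
\dot\Pi_{a,w}=\tau^{-\nu}\big(\beta\cdot w-\nu\tau^{-1}(a+w\cdot x),\,-w\big).
\]
For $0<\theta\le\frac18$ we use the rescaled norm $\|\xi\|_\theta=\theta^\nu\|\xi(\theta\,\cdot)\|_{H^k(B_4)}$.

\begin{lemma}\label{lem_lin}
Let $\psi$ be a smooth solution of \eqref{linear} in $\cC$ with $\|\p\psi(-1)\|_{H^k(B_4)}\le1$. There are $a\in\R$ and $w\in\R^n$, with $|a|+|w|\les1$, such that
\[
\|\p\psi(t)-\dot\Pi_{a,w}(t)\|_\theta\le C_0\theta^{1/2}\qquad\text{whenever }0<\theta\le\tfrac18,\quad \theta/2\le\tau\le2\theta .
\]
The constant $C_0$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
Let $S(j,\gamma)$ be the statement $\|\p\psi(t)\|_{H^j(B_3)}\les\tau^{-\gamma}$. Spatial derivatives commute with \eqref{linear}. The energy inequality in $\cC$ therefore gives $S(k,1+\nu+|\beta|)$, and in particular $S(k,\nu+\frac32+J)$.

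Suppose that $S(j,\gamma)$ holds, with $\gamma>1$ and $\gamma\ne\nu+2$. We integrate $\nabla\p_t\psi$ in time and then use \eqref{fuchs}. This gives
\begin{equation}\label{descent}
\|\nabla\psi\|_{H^{j-1}(B_3)}\les\tau^{1-\gamma},\qquad \|\p_t(\tau^{1+\nu}\p_t\psi)\|_{H^{j-2}(B_3)}\les\tau^{\nu+1-\gamma}.
\end{equation}
Integrating the second bound, we obtain $S(j-2,\max(\gamma-1,1+\nu))$. After $J+1$ such steps we reach $S(6,1+\nu)$.

Now apply \eqref{descent} with $j=6$ and $\gamma=1+\nu$. It shows that there is a function $h(x)$, with $\|h\|_{H^4(B_3)}\les1$, such that
\[
\tau^{1+\nu}\p_t\psi=\nu h+O(\tau)\quad\text{in }H^4(B_3).
\]
We take the gradient and integrate in time. Since $\nu\in\{\frac12,1\}$, we find
\[
\tau^\nu\nabla\psi=\nabla h+O(\tau^{1/2})\quad\text{in }H^3(B_3).
\]
The right-hand side of \eqref{fuchs} is then $\beta\cdot\nabla h+O(\tau^{1/2})$ in $H^2(B_3)$. Integrating from $t$ to $0$ gives
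\[
\tau^\nu\p_t\psi=\nu\tau^{-1}h-\beta\cdot\nabla h+O(\tau^{1/2})\quad\text{in }H^2(B_3).
\]
By Sobolev embedding these expansions hold uniformly, and $\|h\|_{C^2}\les1$. Take $a=-h(0)$ and $w=-\nabla h(0)$. By Taylor's formula,
\[
\tau^\nu|\p\psi-\dot\Pi_{a,w}|\les\tau^{1/2}\qquad\text{for }|x|\le8\tau\le 2.
\]
This bounds the $L^2$ part of the norm $\|\cdot\|_\theta$.

The function $\dot\Pi_{a,w}$ is affine in $x$. By $S(k,\nu+\frac32+J)$, the derivatives of order $k$ therefore contribute $O(\theta^{k-\frac n2-\frac32-J})$, which is $O(\theta^{1/2})$. The intermediate derivatives are handled by interpolation on $B_4$.
\end{proof}

\subsection{Improvement at one scale}
We now fix $\theta\le\frac18$ with $C_0\theta^{1/2}\le\frac14$, and we set $\cC^\theta=\cC\cap\{t\le-\theta/2\}$. From here on, constants may depend on this $\theta$.

\begin{lemma}\label{lem_step}
There is $\delta_0>0$ with the following property. Suppose that $|G-G_*|\le\delta_0$ and $|v|\le\delta_0$, and that smooth data on $\{t=-1\}\times\overline B_4$ satisfy
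\[
\|(\p\Phi-\Pi_{0,v})(-1)\|_{H^k(B_4)}\le d\le\delta_0 .
\]
Then the solution exists in $\cC^\theta$, and there $|\p\Phi-\Pi_{0,v}|\les d$. Moreover, there are $a,v'$ with $|a|+|v'-v|\les d$ such that $\widetilde\Phi(t,x)=\theta^{\nu-1}\Phi(a+\theta t,\theta x)$ satisfies
\[
\|(\p\widetilde\Phi-\Pi_{0,v'})(-1)\|_{H^k(B_4)}\le d/2 .
\]
\end{lemma}

\begin{proof}
On the compact set $\cC^\theta$, the function $\Pi_{a,v}$ is smooth and depends smoothly on $(a,v,G)$ near $(0,0,G_*)$. The difference $\Psi=\Phi-\Phi_{0,v}$ solves
\[
\Box\Psi=G'(\Pi_{0,v})\cdot\p\Psi+(\text{terms at least quadratic in }\p\Psi).
\]
On the sections of $\cC^\theta$, $H^k$ is an algebra with uniform constants. So for small $\delta_0$ the energy inequality gives existence in $\cC^\theta$, with $\|\p\Psi(t)\|_{H^k}\les d$.

Let $\psi$ solve \eqref{linear} with the same data as $\Psi$. We have $G'(\Pi_{0,v})=\tau^{-1}G_*'(e^0)+O(\delta_0)$ in $C^k(\cC^\theta)$. A second use of the energy inequality gives $\|\p(\Psi-\psi)(t)\|_{H^k}\les\delta_0d$.

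Let $(a,w)=O(d)$ be given by Lemma \ref{lem_lin} and linearity, and put $v'=v+w$. Then
\[
\p\Phi-\Pi_{a,v'}=\p(\Psi-\psi)+(\p\psi-\dot\Pi_{a,w})-(\Pi_{a,v+w}-\Pi_{0,v}-\dot\Pi_{a,w}).
\]
We evaluate the norm $\|\cdot\|_\theta$ at $t=a-\theta$, where $\theta/2\le\tau\le2\theta$. The first and third terms are $O(\delta_0d)$, and the second is at most $d/4$. The sum is at most $d/2$ if $\delta_0$ is small. Since $\theta^\nu\Pi_{a,v'}(a-\theta,\theta x)=\Pi_{0,v'}(-1,x)$, this is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm_ode}}
Fix $x_0\in B_{1/2}$. Starting from $t_0=0$ and $v_0=0$, we apply Lemma \ref{lem_step} successively to
\[
\Phi_j(t,x)=\theta^{j(\nu-1)}\Phi(t_j+\theta^jt,\,x_0+\theta^jx),\qquad t_{j+1}=t_j+\theta^ja_j .
\]
At step $j$ we can take $d=C2^{-j}\delta$, and we obtain $a_j$ and $v_{j+1}$ with $|a_j|+|v_{j+1}-v_j|\les2^{-j}\delta$. In particular $|v_j|\les\delta$. So the hypotheses of the lemma persist if $\delta_1$ is small.

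The limits $\Theta(x_0)=\lim t_j$ and $v(x_0)=\lim v_j$ exist, and
\[
\theta^{-j}|\Theta(x_0)-t_j|+|v(x_0)-v_j|\les2^{-j}\delta .
\]
Let $\cC_j=(t_j,x_0)+\theta^j\cC^\theta$. The base of $\cC_{j+1}$ lies in $\cC_j$. Hence the union of the $\cC_j$ contains the past of each of its points and carries a smooth solution. This union also contains the segment $[-1,\Theta(x_0))\times\{x_0\}$.

Define $\alpha$ by $\theta^\alpha=\frac12$, and put $d_{x_0}(t,x)=\Theta(x_0)+v(x_0)\cdot(x-x_0)-t$. On $\cC_j$ we have $d_{x_0}\approx\theta^j$, and the pointwise bound of Lemma \ref{lem_step} becomes
\begin{equation}\label{cone}
d_{x_0}^{\,\nu}\,\p\Phi=\kappa(v(x_0))\,(1,-v(x_0))+O(\delta\,d_{x_0}^{\,\alpha}).
\end{equation}
In particular $|\p\Phi(t,x_0)|\to\infty$ as $t\uparrow\Theta(x_0)$. So $\Theta(x_0)$ is the height of the maximal development above $x_0$.

It remains to show that $\nabla\Theta=v$ and that $v$ is H\"older continuous. Let $x_1\in B_{1/2}$ with $\theta^{j+1}<|x_1-x_0|\le\theta^j$. The point $(t_j-\theta^j,x_1)$ lies in $\cC_j$, and hence below the graph of $\Theta$. At this point both \eqref{cone} and its analogue centred at $x_1$ hold. We compare the two expansions in three ways.

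Their sizes give $d_{x_1}\approx d_{x_0}\approx\theta^j$. The quotient $\nabla\Phi/\p_t\Phi$ then gives $|v(x_1)-v(x_0)|\les\delta\theta^{j\alpha}$. Finally, their time components give $|d_{x_1}-d_{x_0}|\les\delta\theta^{j(1+\alpha)}$, which means
\[
|\Theta(x_1)-\Theta(x_0)-v(x_0)\cdot(x_1-x_0)|\les\delta|x_1-x_0|^{1+\alpha}.
\]
Thus $\nabla\Theta=v$ and $\|\Theta\|_{C^{1,\alpha}}\les\delta$. The expansion \eqref{expansion} is \eqref{cone} at $x=x_0$. \qed

\section{The exterior of the spacelike cones}\label{ext}

We return to \eqref{eq} and assume \eqref{data} throughout this section.

\subsection{Preliminaries}
Define
\[
\sigma=u+s(r),\qquad \cH_{\sigma'}=\{\sigma=\sigma',\ -2\le u\le K\},\qquad U=\rho^{-\nu}\phi .
\]
Since $d\sigma=dt-(1-\rho)dr$, the cones $\cH_\sigma$ are spacelike wherever $\rho<1$. We use $(\sigma,u,\omega)$ as coordinates and write $D=\p_\sigma$. Then
\[
L=\rho D,\qquad \p_t=D+\p_u,\qquad \Lb=2\p_t-\rho D .
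\]
We let $\Gamma$ range over $\{\p_t,D,\Omega\}$. The fields $\p_t$ and $D$ commute with every $\Gamma$. The unknowns below vanish for $u\le-1$, and we extend them by zero. Norms on $\cH_\sigma$ refer to the measure $du\,d\omega$.

Put $\chi=(r^2\rho)^{-1}$. In the critical cases $\rho=\chi=r^{-1}=e^{-s}$. In the remaining case these three functions equal $2c^2s^{-1}$, $8c^2s^{-3}$ and $4c^2s^{-2}$. By \eqref{rho}, on $\cH_\sigma$ with $s_1\le\sigma\le2/m$ we therefore have
\begin{equation}\label{coef}
\begin{gathered}
\ep^4\rho\le\chi\le\rho\le\rho_1,\qquad \p_t\rho=\p_t\chi=0,\qquad D\rho\le0,\quad D\chi\le0,\\
|\Gamma^I\rho|+|\Gamma^I\chi|+|\Gamma^Ir^{-1}|\les\rho\qquad(|I|\le N).
\end{gathered}
\end{equation}
The gradient of $\phi$ is given by
\[
\rho^{-\nu}\p\phi=\ell\,\p_tU+\big(0,\ \rho\,\omega\,DU+r^{-1}(\nabla_\omega U-q\,\omega U)\big).
\]
We divide \eqref{polar} by $\rho$ and use $p\nu=1+\nu$. Equation \eqref{eq} becomes
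\begin{equation}\label{eqU}
\cL U:=2D\p_tU-D(\rho DU)-\chi\Delta_\omega U=P(\omega)(\p_tU)^p+\Er[U].
\end{equation}
Here $\Er[U]$ is a polynomial in $U$ and $\Gamma U$ without constant term. Its coefficients, and all their $\Gamma$-derivatives of order at most $N$, are $O(\rho)$.

The cone $\cH_{s_1}$ lies in the time range of Lemma \ref{early}. On it we define
\[
U_1=U|_{\sigma=s_1},\qquad V_1=\p_tU|_{\sigma=s_1},\qquad W_1=\tfrac{p-1}2PV_1^{p-1},\qquad m_1=\max W_1 .
\]

\begin{lemma}\label{init}
On $\cH_{s_1}$ we have $|\Gamma^IU|\le\ep^{-C}$ for $|I|\le N-2$, and $|V_1|\les\ep$. Moreover,
\[
m_1=m(1+O(\ep^{2/5})),
\]
and this maximum is attained at a point $(u_0,\omega_0)$ with $-1<u_0<K/2$.
\end{lemma}

\begin{proof}
We have
\[
D=\frac1{r\rho}\cdot\frac r{t+r}\Big(t\p_t+r\p_r+\sum_i\omega_i(x_i\p_t+t\p_i)\Big).
\]
So $D$ is a combination of the fields $Z$. On $\cH_{s_1}$, its coefficients are bounded together with their $Z$-derivatives. The first bound now follows from \eqref{ks1} and Lemma \ref{early}.

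By \eqref{match}, $V_1=c^{-1}\cR+O(\ep^{3/2})$. Hence $|V_1|\les\ep$, and by \eqref{data}
\[
W_1=\tfrac{p-1}2P\,(c^{-1}\cR)^{p-1}+O(\ep^{2/5}m).
\]
The supremum of the first term over all $(u,\omega)$ is $m$. For $u\ge K/2$, Lemma \ref{early} shows that this term is $O(\ep^{p-1+1/8})=O(\ep^{1/40}m)$. Since $W_1=0$ for $u\le-1$, the remaining assertions follow.
\end{proof}

\subsection{The approximate solution}
We define
\[
\sigma_*=s_1+\frac1{m_1},\qquad \zeta=\sigma_*-\sigma,\qquad \cA=\bigcup_{s_1\le\sigma\le\sigma_*-\la/2}\cH_\sigma .
\]
Since $ms_1\les\ep^{1/2}$, Lemma \ref{init} gives
\begin{equation}\label{sigmastar}
m\sigma_*=1+O(\ep^{2/5}),\qquad \sigma_*\le\ep^{-3}.
\end{equation}
On $\cA$ we put
\begin{align}
\mu&=1-(\sigma-s_1)W_1=m_1\zeta+(\sigma-s_1)(m_1-W_1),\label{mu}\\
\bar V&=V_1\mu^{-\nu},\qquad \bar W=\tfrac{p-1}2P\bar V^{p-1}=W_1/\mu,\notag\\
\bar U(\sigma,u,\omega)&=U_1(u-\sigma+s_1,\omega)+\int_0^{\sigma-s_1}\bar V(\sigma-h,u-h,\omega)\,dh .\label{Ubar}
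\end{align}
Then $\p_t\bar U=\bar V$ and $2D\bar V=P\bar V^p$. The functions $\bar U$ and $U$ have the same Cauchy data on $\cH_{s_1}$.

Let $\gamma=V_1(u_0,\omega_0)\,m_1^{-\nu}$ and $P_0=P(\omega_0)$. From $m_1=W_1(u_0,\omega_0)$ we obtain
\begin{equation}\label{gamma}
\gamma^{p-1}=\frac{2\nu}{P_0},\qquad |\gamma|^{-1}\les1,\qquad |P_0|^{-1}+|V_1(u_0,\omega_0)|^{-1}\le\ep^{-C}.
\end{equation}

\begin{lemma}\label{approx}
On $\cA$ we have
\begin{equation}\label{ap1}
|\bar U|\le\ep^{-C},\qquad |\Gamma^I\bar U|\le\ep^{-C}\zeta^{1-\nu-|I|}\quad(1\le|I|\le N-3),
\end{equation}
and
\begin{equation}\label{ap2}
\int_{s_1}^{\sigma_*-\la/2}\sup_{\cH_\sigma}|\bar W|\,d\sigma\les\log\frac1\la .
\end{equation}
At points where $\zeta=\la+O(\la^2)$ and $|u-u_0|+|\omega-\omega_0|\les\la$, we also have
\begin{equation}\label{ap3}
|\gamma^{-1}\la^\nu\,\bar V-1|\le\ep^{-C}\la,\qquad |\p_u\bar U|\le\ep^{-C}.
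\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mu}, $\mu\ge m_1\zeta$. The derivatives of $\mu$ and $V_1$ are at most $\ep^{-C}$, and $\zeta\le\ep^{-3}$. Hence $|\Gamma^I\bar V|\le\ep^{-C}\zeta^{-\nu-|I|}$. Differentiating \eqref{Ubar}, we get
\[
|\Gamma^I\bar U|\le\ep^{-C}+\ep^{-C}\int_0^{\sigma_*}(\zeta+h)^{-\nu-|I|}\,dh .
\]
This proves \eqref{ap1}; for $I=0$ we use $\nu\le1$ and $\log(1/\la)=\ep^{-1/4}$.

Where $W_1\ge0$ we have $0\le\bar W\le1/\zeta$. Where $W_1<0$ we have $|\bar W|\le(1+\sigma-s_1)^{-1}$, since $|W_1|\le1$. This proves \eqref{ap2}.

For \eqref{ap3} we use that $(u_0,\omega_0)$ is an interior maximum, so that $dW_1$ vanishes there. At the points in question $m_1-W_1\le\ep^{-C}\la^2$. Thus $\mu=m_1\la+O(\ep^{-C}\la^2)$, and the first bound follows from \eqref{gamma}.

For the same reason $|\p_uW_1(u-h,\omega)|\le\ep^{-C}(\la+h)$ for $h\ge0$. Now
\[
\p_u\bar V=\mu^{-\nu}\p_uV_1+\nu(\sigma-s_1)\mu^{-\nu-1}V_1\,\p_uW_1 .
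\]
It follows that $|\p_u\bar V(\sigma-h,u-h,\omega)|\le\ep^{-C}(\la+h)^{-\nu}$. We insert this in the $u$-derivative of \eqref{Ubar} and integrate as in the case $I=0$ above.
\end{proof}

\subsection{Energy and weighted energy inequality}
For a function $\psi$ on $\cA$ we define
\[
E[\psi](\sigma)=\int_{\cH_\sigma}\Big((\p_t\psi)^2+(D\psi)^2-\rho\,D\psi\,\p_t\psi+\chi|\nabla_\omega\psi|^2\Big)\,du\,d\omega .
\]
Since $\rho\le1$, the integrand is comparable to $(\p_t\psi)^2+(D\psi)^2+\chi|\nabla_\omega\psi|^2$. The first term is the flux of the transversal derivative, which a null cone would not provide.

\begin{lemma}\label{energy}
Let $\psi$ be smooth and vanish for $u\le-1$. Then
\[
E[\psi]^{1/2}(\sigma)\le E[\psi]^{1/2}(s_1)+C\int_{s_1}^\sigma\|\cL\psi\|_{L^2(\cH_{\sigma'})}\,d\sigma' .
\]
\end{lemma}

\begin{proof}
We use the multiplier $\p_t$ and the weighted multiplier $D=\rho^{-1}L$. Modulo divergences on the sphere,
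\begin{align*}
\p_t\psi\,\cL\psi&=D\big((\p_t\psi)^2-\rho D\psi\,\p_t\psi\big)+\tfrac12\p_t\big(\rho(D\psi)^2+\chi|\nabla_\omega\psi|^2\big),\\
D\psi\,\cL\psi&=\p_t\big((D\psi)^2\big)+\tfrac12D\big(\chi|\nabla_\omega\psi|^2-\rho(D\psi)^2\big)-\tfrac12(D\rho)(D\psi)^2-\tfrac12(D\chi)|\nabla_\omega\psi|^2 .
\end{align*}
We add these identities, write $\p_t=D+\p_u$, and integrate over $\cH_\sigma$. The $D$-derivatives add up to $dE/d\sigma$. The $u$-derivatives produce the integral of $(1+\frac\rho2)(D\psi)^2+\frac\chi2|\nabla_\omega\psi|^2$ over $\{u=K\}$, which is nonnegative. The last two terms are nonnegative by \eqref{coef}. Hence $dE/d\sigma\le CE^{1/2}\|\cL\psi\|_{L^2}$.
\end{proof}

\subsection{Error estimates and boundedness of energies}

\begin{proposition}\label{close}
The solution extends smoothly to $\cA$. There the difference $\psi=U-\bar U$ satisfies $|\Gamma^I\psi|\le\rho_1^{1/3}$ for $|I|\le14$.
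\end{proposition}

\begin{proof}
Both $u$ and $\sigma$ are nondecreasing along future causal curves in $\cA$, and $\phi=0$ for $u\le-1$. So the solution in $\cA$ is determined by its data on $\cH_{s_1}$, and it suffices to prove a priori estimates. By \eqref{eqU},
\begin{equation}\label{eqpsi}
\cL\psi=P\big((\bar V+\p_t\psi)^p-\bar V^p\big)+\Er[\bar U+\psi]+D(\rho D\bar U)+\chi\Delta_\omega\bar U .
\end{equation}
For $0\le j\le16$ we set
\[
\cE_j(\sigma)=\sup_{s_1\le\sigma'\le\sigma}\ \sum_{|I|\le j}E[\Gamma^I\psi]^{1/2}(\sigma'),\qquad \cE_{-1}=0 .
\]

\noindent{\bf Step 1. The initial cone.} On $\cH_{s_1}$ we have $\psi=\p_t\psi=0$. We also have
\[
2D\p_t\psi=P\big((\bar V+\p_t\psi)^p-\bar V^p\big)+\Er[U]+D(\rho DU)+\chi\Delta_\omega U .
\]
We differentiate this identity and use Lemma \ref{init}. By induction on the number of $D$'s, all derivatives of $\p_t\psi$ of order at most $16$ are $O(\ep^{-C}\rho_1)$ on $\cH_{s_1}$. Since $D=\p_t-\p_u$, and $\p_u,\Omega$ are tangent to $\cH_{s_1}$, the same bound holds for $\Gamma^I\psi$ with $|I|\le17$. Thus $\cE_{16}(s_1)\le\ep^{-C}\rho_1$.

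\smallskip
\noindent{\bf Step 2. Bootstrap assumption.} Suppose that the solution exists up to some $\cH_\sigma\subset\cA$, and that
\begin{equation}\label{BA2}
\cE_{16}(\sigma)\le\rho_1^{1/2}.
\end{equation}
Let $|I|\le j\le16$. Integrating $D\Gamma^I\psi$ in $\sigma$ gives the first of the bounds
\begin{equation}\label{L2}
\|\Gamma^I\psi\|_{L^2(\cH_\sigma)}\le\ep^{-C}(\rho_1+\cE_j),\qquad \|\rho\,\Gamma\Gamma^I\psi\|_{L^2(\cH_\sigma)}\le\ep^{-C}\rho_1^{1/2}\cE_j .
\end{equation}
The second follows from $\rho\le\ep^{-2}\rho_1^{1/2}\chi^{1/2}$. The cylinder $[-2,K]\times\Sph^{n-1}$ has dimension at most three, and its Sobolev constants are uniform in $K$. By \eqref{BA2}, \eqref{L2} and \eqref{hier}, it follows that
\begin{equation}\label{Linf}
|\Gamma^I\psi|\le\rho_1^{1/3},\qquad |I|\le14 .
\end{equation}

\noindent{\bf Step 3. Error estimates.} We apply $\Gamma^I$ with $|I|\le j\le16$ to \eqref{eqpsi}. By \eqref{ap1}, all derivatives of $\bar U$ that occur are bounded by $\la^{-C}$. In each product, \eqref{Linf} applies to all factors of $\psi$ but one. The terms of $\cL\Gamma^I\psi$, with their bounds in $L^2(\cH_\sigma)$, are as follows.
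\begin{enumerate}
\item The leading linear term $2p\nu\,\bar W\,\p_t\Gamma^I\psi$ is bounded by $C\sup|\bar W|\,\cE_j$.
\item The linear terms in which a derivative falls on $\bar W$ are bounded by $\la^{-C}\cE_{j-1}$.
\item The other terms coming from the first bracket in \eqref{eqpsi} are at least quadratic in the functions $\p_t\Gamma^{I'}\psi$, $|I'|\le j$. They are bounded by $\la^{-C}\rho_1^{1/3}\cE_j$.
\item The commutator $[\cL,\Gamma^I]\psi$, and the terms of $\Gamma^I\Er[\bar U+\psi]$ that contain $\psi$, carry a coefficient $O(\rho)$ and at most $j+1$ derivatives on each factor of $\psi$. By \eqref{L2} they are bounded by $\la^{-C}(\rho_1^{1/2}\cE_j+\rho_1)$.
\item The terms without $\psi$ carry a coefficient $O(\rho)$ and are bounded by $\la^{-C}\rho_1$.
\end{enumerate}

\noindent{\bf Step 4. Improvement of the bootstrap assumption.} Lemma \ref{energy} and \eqref{sigmastar} now give
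\[
\cE_j(\sigma)\le\la^{-C}\big(\rho_1+\cE_{j-1}(\sigma)\big)+\int_{s_1}^\sigma\Big(C\sup_{\cH_{\sigma'}}|\bar W|+\la^{-C}\rho_1^{1/3}\Big)\cE_j(\sigma')\,d\sigma' .
\]
By \eqref{ap2} and \eqref{hier}, the coefficient of $\cE_j$ has integral $O(\log(1/\la))$. Gronwall's inequality yields $\cE_j\le\la^{-C}(\rho_1+\cE_{j-1})$. By induction, $\cE_{16}\le\la^{-C}\rho_1$.

In view of \eqref{hier}, this improves \eqref{BA2}. So the solution extends to all of $\cA$, and \eqref{Linf} holds there.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
Let $r_0$ be the radius of the point of contact $(\sigma_*,u_0,\omega_0)$, so that $s(r_0)=\sigma_*-u_0$. Put $\rho_0=\rho(r_0)$. By \eqref{rho} and \eqref{hier},
\begin{equation}\label{rho0}
r_0\rho_0\ge1,\qquad \rho_0\le\rho_1\le\la^2 .
\end{equation}
We rotate the spatial axes so that $\omega_0$ is the last basis vector, and we write $x=(x',x_n)$.

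\smallskip
\noindent{\bf Step 1. The boost.} We introduce affine coordinates $X=(X^0,X',X^n)$ by
\[
t-x_n=u_0+\frac\la2(X^0-X^n),\qquad t+x_n=u_0+2r_0+\frac\la{\rho_0}(X^0+X^n),\qquad x'=\frac{\la X'}{\sqrt{2\rho_0}} .
\]
The Minkowski metric in $(t,x)$ equals $\la^2/(2\rho_0)$ times the Minkowski metric in $X$, and the time orientations agree. The gradients are related by $\p_{t,x}=\la^{-1}A\,\p_X$, where the matrix $A$ satisfies
\[
A\xi=(\xi_0-\xi_n)(1,-\omega_0)+O(\rho_0^{1/2}|\xi|).
\]
Define
\[
\Phi(X)=\gamma^{-1}\la^{\nu-1}\rho_0^{-\nu}\phi=\gamma^{-1}\la^{\nu-1}(\rho/\rho_0)^\nu\,U .
\]
By the homogeneity of $F$ and \eqref{gamma}, $\Phi$ solves \eqref{eqG} with
\[
G(\xi)=\tfrac12\gamma^{p-1}F(A\xi)=\frac\nu{P_0}F(A\xi).
\]
Consequently
\begin{equation}\label{Gclose}
|G-G_*|\le\ep^{-C}\rho_1^{1/2},\qquad G_*(\xi):=\nu(\xi_0-\xi_n)^p .
\end{equation}
For this $G_*$ we have $|\beta|=1+\nu\le2$. In Section \ref{ode} we may therefore take $J=2$ and $k=12$.

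\smallskip
\noindent{\bf Step 2. The data after the boost.} We work in the region $|X|\le10$. By \eqref{rho0}, $x_n=r_0(1+O(\la))$ there, and
\[
r-x_n=\frac{|x'|^2}{r+x_n}=O(\la^2),\qquad r-r_0=\frac\la{2\rho_0}(X^0+X^n)+O(\la).
\]
Moreover $|s^{(j)}(r)|\les\rho_0r_0^{1-j}\le\rho_0^j$ for $j\ge1$. It follows that
\begin{equation}\label{chart}
\begin{gathered}
u=u_0+\tfrac\la2(X^0-X^n)+O(\la^2),\qquad \sigma=\sigma_*+\la X^0+O(\la^2),\\
\omega=\omega_0+O(\la^2),\qquad \rho/\rho_0=1+O(\la).
\end{gathered}
\end{equation}
These error terms obey the same bounds after any fixed number of $X$-derivatives.

By \eqref{chart}, the disc $\Sigma=\{X^0=-1,\ |(X',X^n)|\le5\}$ lies in the interior of $\cA$, and \eqref{ap3} applies on it. Lemma \ref{approx} and Proposition \ref{close} give, on $\Sigma$,
\begin{equation}\label{onSigma}
\begin{gathered}
|\gamma^{-1}\la^\nu\p_tU-1|\le\ep^{-C}\la,\qquad |U|+|\p_uU|\le\ep^{-C},\\
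|\Gamma^IU|\le\ep^{-C}\la^{1-\nu-|I|}\qquad(1\le|I|\le14).
\end{gathered}
\end{equation}
We use \eqref{chart}, the identity $DU=\p_tU-\p_uU$ and $\nu\ge\frac12$. They give
\[
\p_X\Phi=\gamma^{-1}\la^\nu\Big(\p_tU\,e^0+O\big(|\p_uU|+|U|+\la|\Gamma U|\big)\Big)=e^0+O(\ep^{-C}\la^{1/2})\qquad\text{on }\Sigma .
\]

Every $X$-derivative of positive order of $\sigma$, $u$, $\omega$ and $\rho/\rho_0$ is $O(\la)$. So \eqref{onSigma} and the chain rule also give $\|\p_X\Phi\|_{C^{13}(\Sigma)}\le\ep^{-C}$. By interpolation,
\begin{equation}\label{Phiclose}
\|\p_X\Phi-e^0\|_{C^{12}(\Sigma)}\le\ep^{-C}\la^{1/26}.
\end{equation}

\noindent{\bf Step 3. Conclusion.} By \eqref{hier}, the right-hand sides of \eqref{Gclose} and \eqref{Phiclose} tend to zero with $\ep$. Theorem \ref{thm_ode} therefore applies.

Since $\Sigma\subset\cD$, the solution which it provides continues $\phi$. The graph of $\Theta$ is thus a $C^{1,\alpha}$ spacelike hypersurface contained in the boundary of $\cD$. In the coordinates $(t,x)$, a neighbourhood of any of its points is the graph of $\cT$ over an open set $\mathcal O$, with $\cT\in C^{1,\alpha}(\mathcal O)$ and $|\nabla\cT|<1$.

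Let $x\in\mathcal O$. The line $t\mapsto(t,x)$ is transversal to the graph. Along this line, \eqref{expansion} says that $\p_X\Phi$ is asymptotic to the gradient of the plane solution \eqref{plane} that is singular on the tangent plane of the graph. In the original variables this is a plane solution of \eqref{eq} with conormal $(1,-\nabla\cT(x))$. This proves \eqref{profile}, and substituting the plane solution into \eqref{eq} gives the relation for $\varkappa$.

On the graph we have $|t-r_0|\les K+\la/\rho_0$. Hence $s(t)=s(r_0)+O(1)=\sigma_*+O(K)$. By \eqref{sigmastar},
\[
m\,s(\cT(x))=1+O(\ep^{2/5}),\qquad x\in\mathcal O .
\]
This proves (2). Since $T_*\le\cT(x)$, it also proves the upper bound in (1). The lower bound is Proposition \ref{lower}. \qed

\section{Necessity of the null and Agemi conditions}\label{appl}

We use the following classical properties of the radiation field, for $n\in\{2,3\}$ and smooth data supported in $\{|x|\le1\}$. See \cite[Section 6.2]{H2} and \cite{LP}.
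\begin{enumerate}
\item[(R1)] $\cR$ is smooth, and for each $\omega$ the function $\cR(\cdot,\omega)$ is integrable with integral zero. If $n=3$, it is supported in $[-1,1]$.
\item[(R2)] For $z>0$, the Fourier transform of $\cR(\cdot,\omega)$ at $z$ is a fixed nonzero multiple of $z^q(\hat g+iz\hat f)(-z\omega)$. Moreover $2\|\cR\|^2_{L^2(\R\times\Sph^{n-1})}=\|\nabla f\|_{L^2}^2+\|g\|_{L^2}^2$.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm_class}}
We begin with (1). The rescaling $\phi\mapsto R^{\nu-1}\phi(Rt,Rx)$ preserves the equation. It divides the lifespan by $R$ and multiplies $\fm$ by $R^{(\nu-q)(p-1)}$. This factor is $1$ in the critical cases and $R^{1/2}$ otherwise. The statement is therefore invariant, and we may assume that the data are supported in $\{|x|\le1\}$.

Suppose that $\fm(f,g)=0$. If $p=2$, then $P\cR\le0$, and (R1) forces $P\cR=0$. As $P$ is real analytic and not identically zero, $\cR=0$.

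If $p=3$, then $\cR(\cdot,\omega)=0$ for all $\omega$ in the nonempty open set $\{P>0\}$. By (R2), the function $\hat g(\xi)+i|\xi|\hat f(\xi)$ vanishes on an open cone. It is real analytic on the connected set $\R^2\setminus\{0\}$, so it vanishes identically. Since $\cR$ is real, we again get $\cR=0$.

In both cases (R2) gives $f=g=0$, which is excluded. Hence $\fm(f,g)>0$.

For small $\eta>0$ we choose $\ep$ so that $c\,\ep=\eta\|(f,g)\|_N$. Then $\ep\to0$ as $\eta\to0$. Since $c^{p-1}=c$,
\[
\fm(\eta f,\eta g)=\eta^{p-1}\fm(f,g)=c\,\ep^{p-1}\frac{\fm(f,g)}{\|(f,g)\|_N^{p-1}} .
\]
So \eqref{data} holds for small $\eta$, and (1) follows from Theorem \ref{thm_main}.

We turn to (2). If \eqref{cases} fails, then $q>\nu$ and small solutions are global by \cite{K1}. If $(n,p)=(2,3)$ and $P\le0$, they are global by \cite{Ho,Ku}. If $p=2$ and $P\equiv0$, then $F(\p\phi)=b((\p_t\phi)^2-|\nabla\phi|^2)$ for a constant $b$. For $b\ne0$, Nirenberg's substitution $w=1-e^{-b\phi}$ reduces \eqref{eq} to $\Box w=0$, and $|w|<1$ for all time if $\eta$ is small. \qed

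\subsection{Proof of Theorem \ref{thm_unif}}
Let $\ep=\|(f,g)\|_N$ and $a=\|(f,g)\|_0$. Here $c=1$, so it suffices to show that $\fm\ge\ep^{11/10}$.

We first note that $|P|^{-1/5}$ is integrable on $\Sph^2$. Fix $\omega_1$ with $P(\omega_1)\ne0$. On each great circle through $\omega_1$ we can write $|P|=|Q(z)|$ with $|z|=1$, where $Q$ is a polynomial of degree at most four and $z=1$ corresponds to $\omega_1$. If $z_j$ are its roots, then
\[
|Q(z)|=|P(\omega_1)|\prod_j\frac{|z-z_j|}{|1-z_j|}\ge3^{-4}|P(\omega_1)|\prod_j\min(1,|z-z_j|).
\]
Since $4/5<1$, H\"older's inequality bounds the integral of $|P|^{-1/5}$ uniformly over these circles. This proves the integrability.

By (R1), $\int|P\cR|=2\int\max(P\cR,0)\les\fm$, where the integrals are over $[-1,1]\times\Sph^2$. We now use Poincar\'e's inequality, (R2), the bound $|\cR|\les\ep$ from \eqref{ks1}, and H\"older's inequality. They give
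\[
a^2\les\int\cR^2\les\ep^{11/6}\int|\cR|^{1/6}\le\ep^{11/6}\Big(\int|P\cR|\Big)^{1/6}\Big(\int|P|^{-1/5}\Big)^{5/6}\les\ep^{11/6}\fm^{1/6}.
\]
If $\ep_1\le1$, interpolation between $\|\cdot\|_0$ and $\|\cdot\|_{200N}$ gives $\ep\les a^{199/200}$. Therefore
\[
\fm\gtrsim a^{12}\ep^{-11}\gtrsim\ep^{211/199}.
\]
Since $211/199<11/10$ and $\ep\le\ep_1$, the condition \eqref{data} holds if $\ep_1$ is small. Theorem \ref{thm_main} completes the proof. \qed

\end{document}
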